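# On the scaling limit of the massive XXZ chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The antiferromagnetic XXZ chain, scaled towards the isotropic point at fixed mass, has long been expected to become the SU(2)-invariant Thirring model, that is, the sine-Gordon model at $\beta^2=8\pi$. We prove that the limit exists and determine its particle content. All real-time correlation functions of exponentials of the smeared half-line spin converge. The limit is a local, Poincaré covariant quantum field theory with a mass gap, in which the half-line spin becomes a scalar field with a convergent form factor expansion. At large times this field describes solitons and antisolitons which scatter with the non-diagonal S-matrix of Zamolodchikov and Zamolodchikov. The neutral scattering states span the vacuum sector. The proof rests on bounds for the vertex operators of $U_q(\widehat{\mathfrak{sl}}_2)$ that are uniform in the limit. It uses no explicit form factors.

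## 1 Introduction

The static correlation functions of the XXZ chain are known in great detail. Jimbo, Miki, Miwa and Nakayashiki [1] wrote the density matrix in the massive regime as a trace of vertex operators and evaluated it as a multiple integral. The integrals were later recovered from the Bethe ansatz [2, 3]. Jimbo, Miwa and Smirnov [4] proved a general factorization theorem, and Boos and Göhmann [5] described the two functions that enter it by integral equations. Among the goals named at the end of [5] are the field theoretical scaling limits of the chain. These are hard to reach with formulae for a fixed number of sites, since the number of sites in a physical distance diverges.

Here we study the limit from the massive side. As $\Delta=\cosh\eta$ tends to $1$, the gap closes like $e^{-\pi^2/2\eta}$. McCoy and Wu [6] recognized this as the dynamical mass generation of an asymptotically free field theory. That theory should be the SU(2)-invariant Thirring model, whose S-matrix [7] and form factors [8] were found by the bootstrap method. The vertex operator approach [9, 10, 11] reproduces these formulae term by term. In [9] the description of the space of states is a conjecture, parts of which were verified as formal power series in [12]. Convergence of single terms also says nothing about their sum, about locality, or about states lost in the limit.

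Rigorous results have come from two directions. Constructive field theory has produced the Gross–Neveu model with a bare mass at weak coupling [13], the sine-Gordon model for $\beta^2<8\pi$ in finite volume [14], and the latter model at its free fermion point [15]. For the six-vertex model a massless, Gaussian scaling limit was established recently [16]. The other direction starts from the S-matrix and builds fields localized in wedges [17, 18, 19, 20]. There the difficulty is to show that any observable is localized in a bounded region. This was achieved for scalar and diagonal S-matrices, for sufficiently large regions, while the non-diagonal case was reduced to a conjecture [19, 21]. For the sinh-Gordon model, whose S-matrix is scalar, the convergence of form factor series was proved in [22].

We combine the lattice with the second approach. The chain supplies the local observables, and the wedge-local fields prevent them from disappearing in the limit. To our knowledge this is the first proof that a lattice model converges to a massive relativistic theory with a non-diagonal factorized S-matrix and complete scattering states.

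Section 2 contains the definitions and the theorem. Section 3 describes the chain in terms of spinons, and section 4 introduces the wedge algebras of the limit. In section 5 we give a compactness criterion. We apply it to a single spin in section 6 and to the half-line spin in section 7. Scattering and completeness are the subject of section 8. The statements of section 3 are derived in the appendix.

## 2 The chain and its scaling limit

We consider the infinite chain with Hamiltonian $\sum_j\mathsf h_j$, where

$$\mathsf h_j=J\bigl(-\sigma^x_j\sigma^x_{j+1}-\sigma^y_j\sigma^y_{j+1}+\cosh\eta\;\sigma^z_j\sigma^z_{j+1}\bigr),\qquad 0<\eta\le1 .$$

Rotating every second spin by $\pi$ about the $z$-axis gives the convention of [5]. We fix the lattice spacing $a$ and the unit of energy by

$$L=\frac{\pi^2}{2\eta},\qquad a=4e^{-L},\qquad J=\frac{\eta}{2\pi a\sinh\eta}. \tag{2.1}$$

Let $\omega_0,\omega_1$ be the two Néel states given by the trace formula of [1]. We recall it in section 3, where we also see that they are ground states.

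Our observable is the spin $Q_j$ of the half line up to site $j$. It is defined in section 3 and satisfies $Q_j-Q_{j-1}=\frac12\sigma^z_j$. Its exponential is the disorder field of [4, 5]. For real $h\in C_c^\infty(\mathbb R)$ we set

$$Q_\eta(h)=a\sum_j h(aj)\,Q_j$$

and write $Q_\eta(h,t)$ for its time evolution. The choice $h(y)=(f(y)-f(y+a))/a$ gives the ordinary smeared spin density $\frac12\sum_jf(aj)\sigma^z_j$.

The limit will be described by the sine-Gordon S-matrix at $\beta^2=8\pi$ [7]. With $s=i\theta/2\pi$ it reads

$$S(\theta)=\frac{\Gamma(s)\Gamma(\frac12-s)}{\Gamma(-s)\Gamma(\frac12+s)}\begin{pmatrix}1&&&\\&c&b&\\&b&c&\\&&&1\end{pmatrix},\qquad b=\frac{\theta}{i\pi-\theta},\quad c=\frac{i\pi}{i\pi-\theta}. \tag{2.2}$$

Conjugation by $\sigma^z\otimes1$ makes it SU(2) invariant. An $n$-particle wave function is an $f\in L^2(\mathbb R^n,(\mathbb C^2)^{\otimes n})$ with

$$f(\dots,\theta_j,\theta_{j+1},\dots)=S_{j,j+1}(\theta_{j+1}-\theta_j)\,f(\dots,\theta_{j+1},\theta_j,\dots). \tag{2.3}$$

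Let $\mathcal K$ be the direct sum of these spaces, $\Omega$ its vacuum, $\Pi_n$ the projection onto $n$ particles, and $\mathrm{Sym}$ the orthogonal projection onto the solutions of (2.3). Energy, momentum and charge are

$$H=\sum_j\cosh\theta_j,\qquad P=\sum_j\sinh\theta_j,\qquad S^z=\tfrac12\sum_j\sigma^z_j .$$

Boosts shift all rapidities by the same amount. The neutral subspace is $\mathcal K^0=\ker S^z$.

A wave function is determined by its outgoing part, the restriction to $\theta_1<\dots<\theta_n$. It is equally determined by its incoming part, the restriction to $\theta_1>\dots>\theta_n$. The two are related by a product of $n(n-1)/2$ matrices (2.2). For $|v|<1$ let $Q^+(v)$ act on the outgoing part as $\frac12\sum_{\tanh\theta_j<v}\sigma^z_j$, and let $Q^-(v)$ act on the incoming part as $\frac12\sum_{\tanh\theta_j>v}\sigma^z_j$. These are the charges of the particles to the left of the ray $y=vt$ in the far future and in the far past.

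**Theorem.** *There are self-adjoint operators $Q(h)$ on $\mathcal K$ such that the following holds, with $Q(h,t)=e^{itH}Q(h)e^{-itH}$.*

*(a) For $i=0,1$, all test functions and all real times,*

$$\lim_{\eta\to0}\omega_i\bigl(e^{iQ_\eta(h_1,t_1)}\cdots e^{iQ_\eta(h_m,t_m)}\bigr)=\bigl\langle\Omega,e^{iQ(h_1,t_1)}\cdots e^{iQ(h_m,t_m)}\Omega\bigr\rangle .$$

*On the left the $h_k$ may be replaced by families converging to them in $C_c^\infty$.*

*(b) There is an isotone, local and Poincaré covariant net of von Neumann algebras $\mathcal A(O)$ on $\mathcal K^0$, indexed by the double cones of Minkowski space. It contains $e^{iQ(h,t)}$ whenever $\operatorname{supp}h\times\{t\}\subset O$.*

*(c) $Q$ is a Lorentz scalar. The wave functions of $Q(h)\Omega$ are $\hat h(P)\ell_n$, where $\hat h(P)=\int h(y)e^{-iyP}dy$ and the form factors $\ell_n$ depend only on rapidity differences. The two-point function of the chain converges to the absolutely convergent series*

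$$\sum_{n=2,4,\dots}\int d^n\theta\;\overline{\hat h(P)}\,\hat h'(P)\,e^{-itH}\,|\ell_n(\theta)|^2 .$$

*(d) Let $\int h=\alpha$ and $h_t(y)=|t|^{-1/2}h\bigl(|t|^{-1/2}(y-vt)\bigr)$. Then $e^{iQ(h_t,t)}\to e^{i\alpha Q^\pm(v)}$ strongly as $t\to\pm\infty$.*

*(e) The vectors $e^{iQ(h_1,t_1)}\cdots e^{iQ(h_m,t_m)}\Omega$ span $\mathcal K^0$, and $\Omega$ is cyclic for every $\mathcal A(O)$.*

No subsequence and no field renormalization are needed in (a). Part (d) shows that the particles of $\mathcal K$ are those registered by the field at large times, so that (2.2) is their S-matrix. Together with (e) it expresses asymptotic completeness. It is through this S-matrix that we identify the limit with the Thirring model.

## 3 The spinon representation of the chain

Put $x=e^{-\eta}$ and $q=-x$. Let $\mathcal H=\mathcal H_0\oplus\mathcal H_1$ be the Hilbert space completion of the two level one modules of $U_q(\widehat{\mathfrak{sl}}_2)$. We denote by $D$ the principal grading and by $\Sigma$ the operator $(-1)^i$ on $\mathcal H_i$. Let $Q$ be half the $\mathfrak{sl}_2$ weight, shifted by a constant so that $\operatorname{tr}x^{2D}Q=0$.

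Following [9, 10] we take the Hilbert–Schmidt operators on $\mathcal H$ as the space of states $\mathcal F$. The normalized restriction of $x^D$ to $\mathcal H_i$ is called $\Omega_i$, and on the lattice $\Omega=(\Omega_0+\Omega_1)/\sqrt2$. Operators on $\mathcal H$ act on $\mathcal F$ from the left. The bounded ones form an algebra $\mathcal M$ with commutant $\mathcal M'=\mathcal C\mathcal M\mathcal C$, where $\mathcal Cf=f^\dagger$. All claims about the vertex operators in this section are proved in the appendix.

The normalized type I vertex operators $u_\pm(\zeta)$, $|\zeta|=1$, are bounded and satisfy

$$u_\mu u_\nu^\dagger=\delta_{\mu\nu},\qquad \sum_\mu u_\mu^\dagger u_\mu=1,\qquad u_\mu Q=(Q+\mu/2)u_\mu . \tag{3.1}$$

The transfer matrices $T(\zeta)f=\sum_\mu u_\mu(\zeta)fu_{-\mu}(\zeta)$ are commuting unitaries which exchange $\Omega_0$ and $\Omega_1$. For $B\in\mathcal M$ we have $T(\zeta)^{-1}BT(\zeta)=\sum_\mu u_\mu^\dagger Bu_\mu$. These operators commute with the matrix units $E^{\mu\nu}(\zeta)=u_\mu^\dagger(\zeta)u_\nu(\zeta)$, and

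$$Q-T(\zeta)^{-1}QT(\zeta)=\tfrac12\bigl(E^{++}(\zeta)-E^{--}(\zeta)\bigr). \tag{3.2}$$

With $T=T(1)$, the matrix units of site $j$ are $T^jE^{\mu\nu}(1)T^{-j}$. We set $Q_j=T^jQT^{-j}$ and $\mathcal M_j=T^j\mathcal MT^{-j}$. The trace formula of [1] is $\omega_i=\langle\Omega_i,\cdot\,\Omega_i\rangle$.

*Particles.* Let

$$\xi(\theta)=e^{-i\eta\theta/\pi},\qquad\varsigma(\theta)=\sum_{l\in\mathbb Z}\operatorname{sech}(\theta-2lL),\qquad p(\theta)=\int_0^\theta\varsigma(s-L)\,ds .$$

Define $\mathcal K_\eta$ like $\mathcal K$, with rapidities in $I=(-L,L)$ and with $S_\eta(\theta)=-\check R(\xi(\theta))$ in place of $S$. Here $\check R$ is the six-vertex matrix (A.1). Then

$$\mathcal F=\mathcal K_\eta\otimes\mathbb C^2,\qquad T(\xi(u))=\exp\Bigl(i\sum_jp(u-\theta_j)\Bigr)\,\mathsf s,\qquad\Sigma=(-1)^n\,\mathsf z . \tag{3.3}$$

The second factor carries the label $i$ of the vacuum. The matrix $\mathsf s$ exchanges the two labels, and $\mathsf z=(-1)^i$ belongs to $\mathcal M'$. The map $f\mapsto[Q,f]$ is the charge $S^z$. The conjugation $\mathcal C$ reverses the order of the particles, flips their spins, conjugates the wave function and multiplies by $\mathsf s^n$.

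The lattice boost $\Gamma(\lambda)f=\xi(\lambda)^Df\,\xi(\lambda)^{-D}$ shifts the rapidities by $\lambda$, as long as they stay in $I$. It fixes $Q\Omega$ and conjugates $u_\mu(\zeta)$ and $T(\zeta)$ into the same operators at $\zeta\xi(\lambda)$.

*Fields.* Let $v_\pm$ be the standard basis of $\mathbb C^2$. On $n$-particle functions put $Z^*_\mu[g]f=\sqrt{n+1}\,\mathrm{Sym}(gv_\mu\otimes f)$, and let $Z_\mu[g]=Z_\mu^*[\bar g]^\dagger$. Let $F$ be a $4L$-periodic function on the two lines $\operatorname{Im}\theta=0,\pi$, and let $\|F\|$ be its $L^2$ norm over $|\operatorname{Re}\theta|\le2L$. We set

$$\phi_\mu[F]=Z^*_\mu[F]+Z_{-\mu}[F(\cdot+i\pi)]+\mu\bigl(Z^*_\mu[F(\cdot+2L)]+Z_{-\mu}[F(\cdot+2L+i\pi)]\bigr)\Sigma, \tag{3.4}$$

where all arguments are restricted to $I$. The adjoint is of the same form, and

$$\|\phi_\mu[F]\Pi_n\|\le C\sqrt{n+1}\,\|F\|,\qquad T(\xi(u))^{-1}\phi_\mu[F]\,T(\xi(u))=\phi_\mu[e^{ip(\theta-u)}F]. \tag{3.5}$$

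On the upper line $e^{ip(\theta+i\pi)}=e^{-ip(\theta)}$. Here and below, constants do not depend on $\eta$.

We call $F$ holomorphic if it lies in the closed span of the powers $\xi(\theta)^m$, $m\in\mathbb Z$. For such $F$ the field is a smeared type II vertex operator. It raises $Q$ by $\mu/2$, and

$$\phi_\mu[F]\in\mathcal M,\qquad\|\phi_\mu[F]\|\le C\,\|(1+|\theta|)F\| . \tag{3.6}$$

For entire $F$ we have $x^D\phi_\mu[F]x^{-D}=\phi_\mu[F(\cdot+i\pi)]$.

*Dynamics.* For every $n\ge1$,

$$T^{-1}T(\zeta)=X_n^+\,\check R_{n-1,n}(\zeta)\cdots\check R_{-n,-n+1}(\zeta)\,X_n^-, \tag{3.7}$$

with unitaries $X_n^+\in\mathcal M_{n-1}'$ and $X_n^-\in\mathcal M_{-n}$, the latter commuting with $Q_{-n}$. Put $H_\eta=\sum_jp'(\theta_j)/a$. If $A$ is local, or a bounded function of $Q_\eta(h)$, then $A$ preserves the domain of $H_\eta$ and

$$[H_\eta,A]=\sum_j[\mathsf h_j,A]. \tag{3.8}$$

Thus $H_\eta$ generates the dynamics. Since it is non-negative and annihilates $\Omega_i$, the $\omega_i$ are ground states.

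## 4 Wedge algebras in the continuum

As $\eta\to0$ we have $S_\eta\to S$, $p/a\to\sinh$ and $\varsigma\to\operatorname{sech}$, locally uniformly with all derivatives. The first limit is that of the $q$-Gamma function. Keeping two terms in $\varsigma$ we also find

$$p'(\theta)/a\ge\tfrac12\cosh\theta\qquad(\theta\in I). \tag{4.1}$$

We extend wave functions by zero. This embeds $\mathcal F$ and $\mathcal K\otimes\mathbb C^2$ into one Hilbert space, and the projection onto the former tends strongly to the projection onto the latter. Operators are extended by zero as well, and their convergence always means strong convergence. For uniformly bounded families it respects products.

The explicit formulae show that $e^{itH_\eta}\to e^{itH}$, that $\mathcal C$, $\Sigma$ and $e^{i\alpha S^z}$ converge, and that $T^r\to e^{-iyP}$ if $r$ is even and $ra\to y$. We keep the symbols $\mathcal C$, $\Sigma$, $\Omega$ for the limits. Thus $\mathcal K$ is identified with the subspace $\mathsf s=1$.

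Let $\mathfrak S$ be the class of functions that are continuous on the strip $0\le\operatorname{Im}\theta\le\pi$, holomorphic inside, and $O((1+|\theta|)^{-2})$. For $F\in\mathfrak S$ insert the periodization $\sum_lF(\theta+4lL)$ into (3.4). The last two terms vanish in the limit on vectors of bounded particle number, and (3.6) gives a uniform bound. Hence the lattice fields converge to the bounded operators

$$\phi_\mu[F]=Z^*_\mu[F]+Z_{-\mu}[F(\cdot+i\pi)], \tag{4.2}$$

which inherit the bound (3.6). These are the wedge-local fields of [17, 20]. Let $M$ be the von Neumann algebra generated by them and by $\Sigma$. We claim that

$$M'=\mathcal CM\mathcal C,\qquad M\cap M'=\mathbb C . \tag{4.3}$$

The algebras $M$ and $\mathcal CM\mathcal C$ commute, because their generators do so on the lattice. The restrictions of $\mathfrak S$ to $\mathbb R$ are dense in $L^2$. Induction on the particle number therefore shows that $\Omega$ is cyclic for both algebras.

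Convolution with Gaussians shows that entire $F$, decaying in every horizontal strip, suffice to generate $M$. For products $A,B$ of such generators the cyclicity of the lattice trace gives $\langle\Omega,AB\Omega\rangle=\langle\Omega,B\,x^{2D}Ax^{-2D}\Omega\rangle$. Here the conjugation shifts all test functions by $2\pi i$. In the limit this is the KMS condition for the boosts, which are therefore the modular group of $(M,\Omega)$ [23].

By Takesaki's theorem [24], a subalgebra which is invariant under the modular group and has the same cyclic vector is the whole algebra. Applied to $\mathcal CM\mathcal C\subset M'$ this gives the first claim. Central elements are fixed by the modular group. The only boost invariant vectors are the vacua, so the centre lies in the span of $1$ and $\Sigma$. Since $\Sigma$ anticommutes with the fields, (4.3) follows.

For $\mathbf y=(y,t)$ let $M(\mathbf y)$ be the conjugate of $M$ by $e^{itH-iyP}$, and write $M(y)$ if $t=0$. This conjugation multiplies $F$ by $e^{i(t\cosh\theta-y\sinh\theta)}$, which is bounded in the strip if $y\le-|t|$. Hence $M(\mathbf y)$ is an isotone, Poincaré covariant family of algebras attached to the left wedges with apex $\mathbf y$.

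Now let $r$ be even and $ra\to y$. A limit of operators in $\mathcal M_r'$ commutes with the generators of $M(y)$. Likewise a limit of operators in $\mathcal M_r$ commutes with $M(y)'$, and so lies in $M(y)$, by (4.3).

## 5 A compactness criterion

Weight can be lost in the limit through a growing number of particles, through large rapidities, or through rapid oscillations of the wave functions. We call a family of vectors *tight* if the first two do not occur. This means that the weight outside $\{n\le R,\ \max|\theta_j|\le R\}$ tends to zero as $R\to\infty$, uniformly in $\eta$. We now show that locality excludes the third possibility.

Let $V$ be either $T^r$, with even $r>0$ and $ra$ convergent, or $T(i)^2$, where $i=\xi(-L)$. In both cases $V$ converges and $V^{-1}\phi_\mu[F]V=\phi_\mu[\vartheta F]$. The function $\vartheta$ is unimodular, and its derivatives are locally bounded uniformly in $\eta$.

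**Lemma.** *Let $A_\eta$ be uniformly bounded. Suppose that it commutes with $V\mathcal M'V^{-1}$, and that it commutes up to a phase with $V^{-1}\phi_\mu[F]V$ for every holomorphic $F$. If $A_\eta\Omega$ is tight, then every sequence $\eta\to0$ has a subsequence along which $A_\eta$ converges.*

*Proof.* Fix $n\ge1$ and a real $\chi\in C_c^\infty(\mathbb R)$. Let $g_k=e^{ik\theta}\chi$ with $k\ge1$. Expand $\bar\vartheta g_k$ into a Fourier series of period $4L$, and let $F$ be the sum of the terms with frequency at least $k/2$. The remaining terms have norm $O(1/k)$, because the derivative of $\bar\vartheta\chi$ is bounded. The function $F$ is holomorphic and has norm $O(e^{-\pi k/2})$ on the upper line. By (3.5),

$$Z^*_\mu[g_k]=V^{-1}\phi_\mu[F]V+O(1/k)$$

on vectors of bounded particle number, and the same holds for the adjoints. We commute the adjoint of the first term past $A_\eta$ and use $Z_\mu[\bar g_k]\Omega=0$. This gives

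$$\|\Pi_{n-1}Z_\mu[\bar g_k]A_\eta\Omega\|\le C/k .$$

Let $f$ be the $n$-particle wave function of $A_\eta\Omega$. Squaring and integrating over $k\ge K$, we see that $\chi(\theta_1)f$ has weight $O(1/K)$ at frequencies above $K$ in the first variable. The same argument applies to $\mathcal CA_\eta\mathcal C$. It shows that $\chi(\theta_n)f$ has weight $O(1/K)$ at frequencies below $-K$ in the last variable.

Uniform one-sided decay of the Fourier weight is preserved under multiplication by a bounded family in $C_c^\infty(\mathbb R^n)$. The exchange relation moves any variable to the first or to the last place, at the cost of such a factor. Hence the Fourier transform of $f\prod_j\chi(\theta_j)$ has uniformly small weight at infinity in all directions. By the Kolmogorov–Riesz theorem and tightness, $A_\eta\Omega$ converges along a subsequence.

Finally let $B$ be a polynomial in the lattice generators of section 4, and put $\tilde B=V\mathcal CB\mathcal CV^{-1}$. Then $A_\eta\tilde B\Omega=\tilde BA_\eta\Omega$ converges. The limits of the vectors $\tilde B\Omega$ are dense. ∎

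## 6 The case of a single spin

The lemma gives subsequences only. To identify the limit we use (3.2) at $\zeta=i$. We show in this section that

$$\sigma_*=E^{++}(i)-E^{--}(i)\quad\text{converges as }\eta\to0. \tag{6.1}$$

The operators $E=E^{\mu\nu}(i)$ have the commutation properties required in the lemma, with $V=T(i)^2$. We must prove that $E\Omega$ is tight.

For $1\le|u|\le L$ and $\zeta=\xi(u)$ we have $|1-x^2\zeta^2|\ge c\eta|u|$. By (A.1), $\check R(\zeta)$ is then a phase times the permutation times $\sigma^z\otimes\sigma^z$, up to $O(1/|u|)$. Inserting this into (3.7) with $n=1$ we obtain

$$T(\zeta)E^{\mu\nu}(1)T(\zeta)^{-1}=\mu\nu\,E^{\mu\nu}(1)+O(1/|u|).$$

We apply this twice, conjugate by $\Gamma(-L)$ and use $T(\zeta)^2\Omega=\Omega$. With $\Theta(u)=\sum_jp(u-L-\theta_j)$ the result is

$$\|(e^{2i\Theta(u)}-1)E\Omega\|^2\le C/u^2 . \tag{6.2}$$

Now $\Theta'(u)=\sum_j\varsigma(u-\theta_j)$, and so $|\Theta''|\le\Theta'$. Suppose that some $|\theta_j|\ge R+1$. Then $\{R\le|u|\le L\}$ contains a unit interval with endpoint $\theta_j$. On it $\Theta'\ge\operatorname{sech}1$, and $\Theta'$ varies by at most a factor $e$. Changing variables from $u$ to $\Theta$ shows that the integral of $|e^{2i\Theta}-1|^2$ over this interval exceeds an absolute positive constant. Integrating (6.2) over $R\le|u|\le L$, we conclude that such configurations have weight $O(1/R)$ in $E\Omega$.

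Moreover, $a\mathsf h_j$ is uniformly bounded. Equation (3.8), conjugated by $\Gamma(-L)$, therefore bounds the expectation of $\sum_j\varsigma(\theta_j)$ in $E\Omega$. This controls the number of particles with $|\theta_j|\le R+1$. So $E\Omega$ is tight.

Take a subsequence along which all four $E^{\mu\nu}(i)$ converge, and call the limits $E^{\mu\nu}$. Let $T_*=\lim T(i)$ and $M_*=T_*^{-1}MT_*$. By (4.3) the $E^{\mu\nu}$ are matrix units in $M\cap M_*'$. For $B\in M$ put

$$B_{\mu\nu}=\sum_\rho E^{\rho\mu}BE^{\nu\rho},\qquad\text{so that}\quad B=\sum_{\mu,\nu}E^{\mu\nu}B_{\mu\nu}.$$

If $B$ is a polynomial in the generators, the lattice version of $B_{\mu\nu}$ is $T(i)^{-1}u_\mu Bu_\nu^\dagger T(i)$. Hence $B_{\mu\nu}\in M_*$, again by (4.3), and by continuity this holds for all $B\in M$. If in addition $B\in M_*'$, then $B_{\mu\nu}$ lies in the centre of $M_*$ and is a scalar.

Thus the $E^{\mu\nu}$ span $M\cap M_*'$, an algebra which does not depend on the subsequence. Within it $E^{+-}$ is fixed up to a phase by the fact that it raises $S^z$ by one. Therefore $E^{++}-E^{--}=[E^{+-},(E^{+-})^\dagger]$ does not depend on the subsequence, which proves (6.1).

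From (3.2) we now obtain

$$(1-T(i)^{-2})\,Q\Omega=\tfrac12(1+T(i)^{-1})\,\sigma_*\Omega .$$

The right hand side converges. For $n\ge1$ the multiplier on the left tends locally uniformly to a non-constant real analytic function. Hence the $n$-particle wave function of $Q\Omega$ converges in $L^2$ on the compact subsets of an open set of full measure. Let $\ell_n$ be the component of the limit with $\mathsf s=1$. It is invariant under a common shift of the rapidities, because $\Gamma(\lambda)$ fixes $Q\Omega$. It vanishes for odd $n$, because $Q\Omega$ is neutral.

## 7 The field Q

Let $X=Q_\eta(h)$ and $\delta_j=ah(aj)$. Everything below is uniform for $h$ in bounded subsets of $C_c^\infty$. We first derive a variant of the twist estimate of Lieb, Schultz and Mattis [25].

The only terms of the Hamiltonian which fail to commute with $X$ are $-2J(K_j+K_j^\dagger)$, where $K_j=\sigma_j^+\sigma^-_{j+1}$. For a bounded function $G$ we have $G(X)K_j=K_jG(X+\delta_j)$, and hence

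$$[\bar G(X),[K_j,G(X)]]=-|G(X)-G(X-\delta_j)|\;K_j\;|G(X+\delta_j)-G(X)| .$$

Since $\|H_\eta^{1/2}A\Omega_i\|^2\le\omega_i([A^\dagger,[H_\eta,A]])$, equation (3.8) gives

$$\|H_\eta^{1/2}G(X)\Omega_i\|^2\le4J\sum_j\max_\pm\|(G(X\pm\delta_j)-G(X))\Omega_i\|^2 . \tag{7.1}$$

By (2.1) we have $4J\sum_j\delta_j^2\le a\sum_jh(aj)^2$, which is bounded. The vector $G(X)\Omega_i$ has label $i$ and an even number of particles. By (4.1) the left hand side of (7.1) therefore dominates the variance of $G(X)$ in $\omega_i$. We draw three conclusions.

First, the vectors $e^{i\lambda X}\Omega$ have bounded energy. They are tight by (4.1).

Second, $\omega_i(Q_j)$ alternates in sign and has modulus at most $\frac14$. Thus $\omega_i(X)=O(a)$, and truncations of $G(X)=X$ give

$$\limsup_{\eta\to0}\|Q_\eta(h)\Omega\|\le\|h\|_{L^2}. \tag{7.2}$$

Third, $X$ has a uniformly bounded exponential moment. We use the argument of [26]. Let $Y=\min(\pm X,R)$ and $m(\lambda)=\omega_i(e^{\lambda Y})$. For $0<\lambda\le1$, (7.1) gives $m(2\lambda)-m(\lambda)^2\le C\lambda^2m(2\lambda)$. For small $\lambda$ iteration yields

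$$m(2\lambda)\le e^{2\lambda\omega_i(Y)}\prod_{k\ge0}(1-C\lambda^24^{-k})^{-2^k},$$

and we let $R\to\infty$.

Choose an even $r$ with $ra\to y$, where $\operatorname{supp}h\subset(-y,y)$. Then $e^{i\lambda X}$ lies in $\mathcal M_r$ and acts on $\mathcal M_{-r}$ as a rotation about the $z$-axis. The lemma applies. Along a subsequence $e^{i\lambda X}$ converges for all rational $\lambda$. By (7.2) it is equicontinuous in $\lambda$ on the vectors $\tilde B\Omega$ of section 5. So it converges for all $\lambda$ to a unitary group $e^{i\lambda X'}$ in $M(y)$. By the moment bound $X'$ has an exponential moment in $\Omega$, and $X\Omega\to X'\Omega$.

On the lattice $X\Omega=a\sum_jh(aj)T^jQ\Omega$. By (3.3) the multiplier tends locally uniformly to $\hat h(P)$ on $\mathsf s=1$ and to zero on $\mathsf s=-1$. Section 6 then shows that

$$X'\Omega=\bigl(\hat h(P)\ell_n\bigr)_{n=2,4,\dots}, \tag{7.3}$$

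whatever the subsequence.

This determines $X'$. Indeed, for $B\in M(y)'$ we have

$$\langle B\Omega,X'^{\,k+1}\Omega\rangle=\langle BX'\Omega,X'^{\,k}\Omega\rangle .$$

So $X'\Omega$ determines all $X'^{\,k}\Omega$. By the exponential moment these determine $e^{i\lambda X'}\Omega$ for small $\lambda$, and $\Omega$ is separating for $M(y)$.

It follows that $e^{i\lambda X}$ converges as $\eta\to0$. The same uniqueness gives $\mathsf sX'\mathsf s=X'$, since $\mathsf s$ normalizes $M(y)$ and fixes (7.3). As $X'$ also commutes with $\mathsf z$, it has the form $Q(h)\otimes1$. Taking products with $e^{itH_\eta}$ proves (a).

In the limit $e^{iQ(h)}e^{iQ(h')}=e^{iQ(h+h')}$, and spatial translations act by translating $h$. If $\operatorname{supp}h\subset(y_-,y_+)$ and $\int h=\alpha$, then

$$e^{iQ(h)}\in M(y_+),\qquad e^{iQ(h)}Be^{-iQ(h)}=e^{i\alpha S^z}Be^{-i\alpha S^z}\quad\text{for }B\in M(y_-). \tag{7.4}$$

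Let $M^0(\mathbf y)$ be the part of $M(\mathbf y)$ which commutes with $S^z$. For a double cone $O$ with left and right corners $\mathbf y_-$ and $\mathbf y_+$ we define

$$\mathcal A(O)=M^0(\mathbf y_+)\cap M^0(\mathbf y_-)',$$

restricted to the neutral vectors with label $0$. Isotony, locality and covariance follow from the corresponding properties of the $M(\mathbf y)$. Together with (7.4) this proves (b).

The statements in (c) about $Q(h)\Omega$ and the two-point function follow from (7.3) and the convergence of $X\Omega$. To obtain covariance at the level of operators, smear $Q$ also in time, with a test function $G$ supported in the left wedge with apex $\mathbf y$. For $B\in M(\mathbf y)'$,

$$Q(G)B\Omega=B\,\bigl(\hat G(H,P)\ell_n\bigr)_n,\qquad\hat G(H,P)=\int G(y,t)e^{itH-iyP}dy\,dt .$$

Since the $\ell_n$ are boost invariant, a boost of $Q(G)$ is $Q$ smeared with the boosted $G$. This completes the proof of (c).

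## 8 Scattering and completeness

We now work on $\mathcal K$. The operators $\tilde Z^*_\mu[g]=\mathcal CZ^*_{-\mu}[\bar g]\mathcal C$ create a particle in the last place of the wave function.

We need one approximation. Let $g\in C_c^\infty$, and let $\varphi_t$ be a real linear combination of $\cosh\theta$ and $\sinh\theta$ with coefficients $O(|t|)$. Suppose that $\varphi_t'\ge c|t|$ on the support of $g$. Integration by parts shows that the Fourier weight of $e^{i\varphi_t}g$ below any fixed frequency tends to zero. We keep a smooth, compactly supported part of its Fourier transform at high frequencies. This gives $F_t\in\mathfrak S$ with $F_t-e^{i\varphi_t}g\to0$ and $F_t(\cdot+i\pi)\to0$ in $L^2(\mathbb R)$. Thus

$$Z^*_\mu[e^{i\varphi_t}g]=\phi_\mu[F_t]+o(1) \tag{8.1}$$

on vectors of bounded particle number. Conjugating by $\mathcal C$, we find that $\tilde Z_\mu^*[e^{i\varphi_t}g]$ is approximated in the same way by fields in $M'$ if $\varphi_t'\le-c|t|$.

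*Proof of (d).* Let $t\to+\infty$; the other case is the same with the order reversed. Consider

$$f=Z^*_{\mu_1}[g_1]\cdots Z^*_{\mu_r}[g_r]\,\tilde Z^*_{\mu_n}[g_n]\cdots\tilde Z^*_{\mu_{r+1}}[g_{r+1}]\,\Omega .$$

Here the $g_j\in C_c^\infty$ have disjoint supports in increasing order. We assume $\tanh\theta<v-2\epsilon$ on the first $r$ supports and $\tanh\theta>v+2\epsilon$ on the others. Such vectors span $\mathcal K$, and $Q^+(v)f=\kappa f$ with $\kappa=\frac12(\mu_1+\dots+\mu_r)$.

We apply (8.1) with $\varphi_t=-t\cosh\theta+(v\mp\epsilon)t\sinh\theta$ and obtain

$$e^{-itH}f=B_t\tilde B_t\Omega+o(1).$$

Here $B_t\in M((v-\epsilon)t)$ is a product of $r$ fields with total charge $\kappa$, and $\tilde B_t\in M((v+\epsilon)t)'$ is a product of $n-r$ fields. For large $t$, (7.4) gives

$$e^{iQ(h_t)}B_t\tilde B_t\Omega=e^{i\alpha\kappa}B_t\tilde B_t\,e^{iQ(h_t)}\Omega .$$

By (7.2), $e^{iQ(h_t)}\Omega\to\Omega$, and by (3.5) the operators $\Pi_nB_t\tilde B_t$ are uniformly bounded. So $\Pi_ne^{iQ(h_t,t)}f\to e^{i\alpha\kappa}f$. Unitarity excludes any other component. ∎

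*Proof of (e).* Let $e$ be the projection onto the closed span in question, which lies in $\mathcal K^0$. It commutes with all $e^{iQ(h,t)}$, and by (d) with all $Q^\pm(v)$. The function $v\mapsto Q^+(v)$ determines the number, the rapidities and the spins of the outgoing particles. These operators therefore generate a maximal abelian algebra, and $e$ is diagonal in the outgoing description. Likewise it is diagonal in the incoming one.

The matrix relating the two descriptions has, for almost all rapidities, no vanishing entry between spin configurations of equal charge. To see this, remove the scalar factors in (2.2). The entries become rational functions. At small positive imaginary rapidity differences all weights $1,b,c$ are positive. At least one term contributes to each entry, because every permutation is a subword of a reduced word for the order reversal. So no entry vanishes identically.

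It follows that $e$ acts on the neutral $n$-particle space as a symmetric scalar function $\epsilon_n(\theta_1,\dots,\theta_n)\in\{0,1\}$, with $\epsilon_0=1$.

Next we show that $\ell_2\ne0$. Take $\alpha=\int h\ne0$, a field $\phi$ of charge $\mu/2$ in $M(y_-)$, and a field $\tilde\phi$ in $M(y_+)'$. By (7.4),

$$Q(h)\phi\Omega=\phi\,Q(h)\Omega+\tfrac12\mu\alpha\,\phi\Omega,\qquad Q(h)\tilde\phi\Omega=\tilde\phi\,Q(h)\Omega .$$

If $\ell_2=0$, the vector $Q(h)\Omega$ contains at least four particles. The symmetry of $Q(h)$ then forces $\langle\tilde\phi\Omega,\phi\Omega\rangle=0$. This is impossible, since both kinds of vectors span the one-particle space. So $\ell_2$ is non-zero for $\theta_1-\theta_2$ in a set $\mathcal E=-\mathcal E$ of positive measure.

Now let $A=e^{iQ(h)}$, let $A_y$ be its translate by $y$, and put $w_y=\Pi_2A_y\Omega$. The modulus of $w_y$ does not depend on $y$. As $y\to-\infty$, each $\tilde Z^*_\mu[g]$ is approximated by fields commuting with $A_y$, by the mirror image of (8.1). Hence, for products of creation operators and then for all $n$-particle vectors $f$,

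$$\Pi_{n+2}A_yf-c_n\,\mathrm{Sym}(w_y\otimes f)\to0,\qquad c_n=\sqrt{(n+2)!/(2\,n!)} .$$

Since $e$ commutes with $A_y$, we get $e\,\mathrm{Sym}(w_y\otimes f)-\mathrm{Sym}(w_y\otimes ef)\to0$ for neutral $f$.

Suppose that $f$ is supported in $K^n$. Where $\theta_1,\theta_2\notin K$, this difference is a constant multiple of $(\epsilon_{n+2}-\epsilon_n)\,w_y\otimes f$. Its modulus does not depend on $y$, so it vanishes. We let $K$ run through the finite unions of rational intervals, and we differentiate with respect to $h$ using (7.3). This gives

$$\epsilon_{n+2}(\theta_1,\theta_2,\boldsymbol\theta)=\epsilon_n(\boldsymbol\theta)\quad\text{for almost all arguments with }\theta_1-\theta_2\in\mathcal E . \tag{8.2}$$

Let $n\ge2$ and apply (8.2) in two ways to $\epsilon_{n+2}(\theta,\theta',\theta'',\dots)$. We obtain $\epsilon_n(\theta,\dots)=\epsilon_n(\theta'',\dots)$ almost everywhere on the set where $\theta-\theta'$ and $\theta'-\theta''$ lie in $\mathcal E$. If $\theta-\theta''$ is small, the admissible $\theta'$ form a set of positive measure. Hence $\epsilon_n$ is constant in each variable. By (8.2) all $\epsilon_n$ equal $\epsilon_0=1$, and the span is $\mathcal K^0$.

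Every $e^{iQ(h,t)}$ is a product of translates of such operators localized in a given $O$. The cyclicity of $\Omega$ for $\mathcal A(O)$ now follows from the spectrum condition by the Reeh–Schlieder argument. ∎

The ordinary spin densities, with $\int h=0$, already suffice in (e). Indeed, let $h'$ have fixed integral, be spread out, and be moved far to the left. Then $e^{iQ(h')}\to1$ strongly, by (7.2) and (7.4).

## 9 Conclusions

We have shown that the massive XXZ chain has a relativistic scaling limit, and that this limit is the theory predicted by the bootstrap. The bare coupling $\eta=\pi^2/(2\ln(4/a))$ vanishes logarithmically with the lattice spacing, while the mass stays equal to one. The limit has local observables in arbitrarily small regions, and its scattering states are complete.

Three features of the chain made this possible. Its type II vertex operators are uniformly bounded and become the wedge-local fields. The twist estimate keeps the energy of the smeared spin finite. Finally, the continuum wedge algebra still contains a single lattice spin as a relative commutant, and this makes the limit unique.

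Some questions remain. We have not treated higher products of the unbounded fields $Q(h,t)$, nor the staggered magnetization, which needs renormalization. We have not compared the $\ell_n$ with the integral formulae of [8]. Other values of $\beta^2$ would require the analogue of section 3 for the XYZ chain.

## Appendix: Derivation of the spinon representation

*Algebraic input.* Write $(z)=\prod_{n\ge0}(1-zx^{4n})$ and

$$\mathsf g=\frac{(x^2)}{(x^4)},\qquad\gamma(\zeta)=\frac{(x^2\zeta^2)}{(x^4\zeta^2)},\qquad\tau(\zeta)=\frac1\zeta\,\frac{(q\zeta^2)(q^3\zeta^{-2})}{(q^3\zeta^2)(q\zeta^{-2})} .$$

The matrix $\check R$ has the shape (2.2), with prefactor and entries

$$\frac{\gamma(\zeta)}{\zeta\,\gamma(1/\zeta)},\qquad b=\frac{q(1-\zeta^2)}{1-q^2\zeta^2},\qquad c=\frac{(1-q^2)\zeta}{1-q^2\zeta^2}. \tag{A.1}$$

It is unitary for $|\zeta|=1$. It satisfies the Yang–Baxter equation, $\check R(\zeta)\check R(1/\zeta)=1$, and the crossing relation $\check R_{-a\,b,\,c\,-d}(\zeta/x)=\check R_{bd,ac}(1/\zeta)$.

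The function $\tau$ is odd and holomorphic near the annulus $\mathbb A=\{1\le|\xi|\le1/x\}$. It is unimodular on $\partial\mathbb A$, its zeros in $\mathbb A$ are $\pm ix^{-1/2}$, and $\tau(\xi/x)=\tau(1/\xi)=1/\tau(\xi)$. Poisson summation gives $\tau(\xi(\theta))=e^{ip(\theta)}$.

We quote the following facts from chapter 6 of [10], where our $\Psi$ is called $\Psi^*$. Both level one modules $V_i$ have principal character $\prod_{n\ge1}(1+z^n)$. The vertex operators are the intertwiners $V_i\to V_{1-i}\otimes\mathbb C^2_\zeta$ and $\mathbb C^2_\xi\otimes V_i\to V_{1-i}$, unique up to normalization. Their components $\Phi_\mu(\zeta)$ and $\Psi_\mu(\xi)$ are Laurent series whose $m$th coefficient raises $D$ by $m$. The former lowers $Q$ by $\mu/2$, the latter raises it by $\mu/2$, and $\Psi_\mu(-\xi)=\mu\Psi_\mu(\xi)\Sigma$. The non-zero matrix elements between highest weight vectors equal one. The normalized intertwiners in the opposite directions have components $\Phi_{-\mu}(\zeta/x)$ and $\Psi_{-\mu}(\xi/x)$.

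Matrix elements of a product of two vertex operators converge if the ratio of the second argument to the first is small. Its modulus must be below $x^{-2}$ for $\Phi\Phi$, below $x^{-1/2}$ for mixed products, and below $x$ for $\Psi\Psi$. In the last case

$$\Psi_{-\mu}(\xi_1)\Psi_\nu(\xi_2)-\frac{\mathsf g\,\delta_{\mu\nu}}2\Bigl(\frac1{1-\xi_2/(x\xi_1)}+\frac{\nu\Sigma}{1+\xi_2/(x\xi_1)}\Bigr) \tag{A.2}$$

continues holomorphically to $0<|\xi_2/\xi_1|<1/x$. As analytic functions,

$$\begin{aligned}\Phi_a(\zeta_1)\Phi_b(\zeta_2)&=\textstyle\sum_{c,d}\check R_{ab,cd}(\zeta_2/\zeta_1)\,\Phi_c(\zeta_2)\Phi_d(\zeta_1),\\ \Psi_a(\xi_1)\Psi_b(\xi_2)&=-\textstyle\sum_{c,d}\check R_{ab,cd}(\xi_1/\xi_2)\,\Psi_c(\xi_2)\Psi_d(\xi_1),\\ \Psi_a(\xi)\Phi_b(\zeta)&=\tau(\xi/\zeta)\,\Phi_b(\zeta)\Psi_a(\xi),\end{aligned} \tag{A.3}$$

$$\mathsf g\sum_\mu\Phi_{-\mu}(\zeta/x)\Phi_\mu(\zeta)=1,\qquad\mathsf g\,\Phi_\mu(\zeta)\Phi_{-\nu}(\zeta/x)=\delta_{\mu\nu}. \tag{A.4}$$

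*Unitarity.* Consider the involution $e_i^\dagger=qt_if_i$, $t_i^\dagger=t_i$ of the Chevalley generators. Its contravariant form on $V_i$ is positive definite. At $q=1$ this is classical [27]. It persists for $0<q<1$, because the Gram matrices are continuous in $q$ and have constant rank. The substitution $t_i\to(-1)^{h_i}t_i$, $f_i\to-(-1)^{h_i}f_i$, where $t_i=q^{h_i}$, turns $q$ into $-q$ and preserves the involution. This defines $\mathcal H$.

The involution is compatible with the coproduct of [10], and $\mathbb C^2_\zeta$ is unitary for $|\zeta|=1$. The adjoint of a vertex operator is therefore the intertwiner in the opposite direction. On the unit circle,

$$\Phi_\mu(\zeta)^\dagger=\Phi_{-\mu}(\zeta/x),\qquad\Psi_\mu(\xi)^\dagger=\Psi_{-\mu}(\xi/x).$$

Now (A.4) says that $u_\mu=\mathsf g^{1/2}\Phi_\mu$ is bounded and satisfies (3.1). Hence $T(\zeta)$ is unitary. It exchanges the vacua because $u_\mu x^D=x^Du_{-\mu}^\dagger$. The transfer matrices commute by the first relation (A.3) and $\check R(\zeta)\check R(1/\zeta)=1$.

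*Boundedness.* For a Laurent polynomial $F$ put $\psi_\mu(F)=\mathsf g^{-1/2}\oint F\Psi_\mu\,d\xi/(2\pi i\xi)$. Then $\psi_\mu(F)^\dagger=\psi_{-\mu}(F^*)$, where $F^*(\xi)=\overline{F(1/(x\bar\xi))}$. In this appendix $\|F\|$ is the norm of $L^2(\partial\mathbb A)$, with normalized measure on each circle. The field of section 3 is $\phi_\mu[F]=\sqrt{8L}\,\psi_\mu(F)$.

For a $\mathbb C^2\otimes\mathbb C^2$-valued function $K(\xi_1,\xi_2)$ let $\psi\psi(K)$ be the product of two fields smeared with $K$, and set

$$W(K)=\psi\psi(K)-\frac12\sum_\nu\oint\bigl(K_{-\nu,\nu}(\xi/x,\xi)+\nu\Sigma\,K_{-\nu,\nu}(-\xi/x,\xi)\bigr)\frac{d\xi}{2\pi i\xi}.$$

By (A.2) this is the integral of $K$ against the analytically continued product over the unit torus.

Let $\pi_\pm$ project onto $v_+\otimes v_-\pm v_-\otimes v_+$, and let $\pi_0=1-\pi_+-\pi_-$. With $\zeta=\xi_2/\xi_1$ and $\varphi(\zeta)=\gamma(\zeta)/(1-x\zeta)$ define

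$$G(\xi_1,\xi_2)=\varphi(\zeta)\pi_++\varphi(-\zeta)\pi_-+\xi_1\gamma(\zeta)\pi_0 .$$

This matrix is holomorphic for $|\zeta|<x^{-2}$ and invertible for $|\zeta|<x^{-1}$. From (A.1) one checks that $G(\xi_1,\xi_2)\check R(\xi_1/\xi_2)=G(\xi_2,\xi_1)$. The second relation (A.3) therefore takes the form

$$W(GK)=0\qquad\text{whenever }K(\xi_1,\xi_2)=K(\xi_2,\xi_1). \tag{A.5}$$

This is a generalized commutation relation of the kind introduced in [28]. On vectors of finite degree it involves only finite sums.

Take $K=(v_+\otimes v_-+v_-\otimes v_+)\bigl(F^*(\xi_1)F(\xi_2)+F(\xi_1)F^*(\xi_2)\bigr)$, and write $\varphi=\sum_{j\ge0}\varphi_j\zeta^j$. Since $\varphi(x)=1/\mathsf g$, (A.5) becomes

$$\sum_{\mu}\sum_{j\ge0}\varphi_j\Bigl(x^j\psi_\mu(\xi^jF)^\dagger\psi_\mu(\xi^jF)+x^{-j}\psi_\mu(\xi^{-j}F)\psi_\mu(\xi^{-j}F)^\dagger\Bigr)=\frac{\|F\|^2}{\mathsf g}. \tag{A.6}$$

The $q$-binomial theorem gives

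$$\varphi(\zeta)=(1+x\zeta)\sum_{l\ge0}(x^2\zeta)^{2l}\prod_{r<l}\frac{1-x^{4r+2}}{1-x^{4r+4}},$$

so $\varphi_j\ge\mathsf g\,x^{2j}>0$. All terms in (A.6) are thus positive, and $\|\psi_\mu(F)\|\le\mathsf g^{-1/2}\|F\|$. This extends $\psi_\mu$ to the closure $\mathfrak H$ of the Laurent polynomials.

To get a bound that is uniform in $\eta$, note that $(1-x^{4r+2})^2\ge(1-x^{4r})(1-x^{4r+4})$. This implies $\mathsf g^2\ge\tanh\eta$. For a unit vector $v$ put $y_j=\psi_\mu(\xi^jF)v$, and let $m=\lceil1/\eta\rceil$. Then (A.6), applied to $F$ and to $(\xi-1)F$, gives

$$\sum_{j<m}\|y_j\|^2\le Cm\|F\|^2,\qquad\sum_{j<m}\|y_{j+1}-y_j\|^2\le Cm\|(\xi-1)F\|^2 .$$

Since $\|y_0\|\le\frac1m\sum_{j<m}\|y_j\|+\sum_{j<m}\|y_{j+1}-y_j\|$, we obtain

$$\|\psi_\mu(F)\|\le C\bigl(\|F\|+\eta^{-1}\|(\xi-1)F\|\bigr),$$

which is (3.6).

*Creation and annihilation operators.* The third relation (A.3) gives $T(\zeta)^{-1}\psi_\mu(F)T(\zeta)=\psi_\mu(\tau(\cdot/\zeta)F)$. Inner functions act in a similar way on the standard subspaces of [29]. We may therefore define operators on $\mathcal F$ by

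$$\psi_\mu(\tau^{-n}F)=T^n\psi_\mu(F)T^{-n},\qquad F\in\mathfrak H .$$

By Runge's theorem $\bigcup_n\tau^{-n}\mathfrak H$ is dense in $L^2(\partial\mathbb A)$. Hence $\psi_\mu$ extends boundedly to this space. The covariance under $T(\zeta)$ and under boosts extends with it, as does the formula for the adjoint. So do the parity relation and (A.5), because $\tau$ is odd, $\tau(\xi/x)\tau(\xi)=1$, and $T\Sigma=-\Sigma T$. In particular (A.5) holds for all smooth symmetric $K$ on $(\partial\mathbb A)^2$.

The vectors $\psi_\mu(\xi^m)\Omega_i$ are mutually orthogonal. Their norms are bounded in $m$; for $m>0$ one uses $\psi_\mu(\xi^m)x^D=x^mx^D\psi_\mu(\xi^m)$. So for $F\in\mathfrak H$ the norm of $\psi_\mu(F)\Omega_i$ is bounded, with an $\eta$-dependent constant, by the norm of $F$ on the inner circle alone. Since $T$ permutes the vacua, this remains true on $L^2(\partial\mathbb A)$. Thus fields supported on the outer circle annihilate the vacua.

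For $g\in L^2(I)$ let $Z^*_\mu[g]$ be $\sqrt{8L}\,\psi_\mu$ applied to $g$, regarded as a function on the half circle $\xi(I)$. Let $Z_{-\mu}[g]$ be the same on the half circle $\xi(I)/x$. Then $Z_\mu[g]=Z^*_\mu[\bar g]^\dagger$ and $Z_\mu[g]\Omega_i=0$, and the parity relation gives (3.4).

Let $f$ be smooth, with $\xi_2$ on the inner half circle and $\xi_1$ on either of the two. There $G$ is invertible. We insert the symmetrization of $G^{-1}f$ into (A.5). Using crossing in the second case we find the Zamolodchikov–Faddeev relations

$$\begin{aligned}Z^*_a(\theta_1)Z^*_b(\theta_2)&=\textstyle\sum_{c,d}S_\eta(\theta_1-\theta_2)_{ab,cd}\,Z^*_c(\theta_2)Z^*_d(\theta_1),\\ Z_a(\theta_1)Z^*_b(\theta_2)&=\textstyle\sum_{c,d}S_\eta(\theta_2-\theta_1)_{bd,ac}\,Z^*_c(\theta_2)Z_d(\theta_1)+\delta_{ab}\,\delta(\theta_1-\theta_2).\end{aligned}$$

*The Fock space.* Let $s_jf$ denote the right hand side of (2.3), with $S_\eta$ in place of $S$. The $s_j$ generate a unitary action of the symmetric group. Consider the map

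$$f\longmapsto(n!)^{-1/2}\int d^n\theta\;f\cdot Z^*(\theta_1)\cdots Z^*(\theta_n)\,\Omega_i .$$

By the first relation it is invariant under this action. By the second, $Z_a(\theta)$ acts on its image by applying $n^{-1/2}(1+s_1+s_1s_2+\dots)$ to $f$ and then fixing the first variable and spin to be $(\theta,a)$. Hence these maps define an isometry of $\mathcal K_\eta\otimes\mathbb C^2$ into $\mathcal F$, on which $Z$ and $Z^*$ act as stated in section 3. The formulae for $T(\zeta)$, $\Sigma$, $S^z$ and $\Gamma(\lambda)$ follow from covariance.

To see that the isometry is onto, we show that the $\psi_\mu(F)$, $F\in\mathfrak H$, together with $\Sigma$ act irreducibly on $\mathcal H$. Consider the span of all products of modes applied to the highest weight vector $|\Lambda_0\rangle$. It contains $|\Lambda_1\rangle$ and $f_0|\Lambda_0\rangle$, which is a multiple of $\psi_+(\xi^{-1})|\Lambda_1\rangle$. By the intertwining property it is stable under $f_0$ and $f_1$. So it is all of $V_0\oplus V_1$.

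The commutant is invariant under conjugation by $e^{isD}$, and is therefore generated by homogeneous elements. Such an element, if it does not raise $D$, maps $|\Lambda_0\rangle$ to a multiple of itself, and hence is a scalar. The others are adjoints of these. This proves irreducibility. The range of the isometry thus contains $\mathcal Mx^D$, which is dense in $\mathcal F$.

Products of at most $n$ modes, applied to the vacua, span the states with at most $n$ particles. Moreover

$$\mathcal C\,\psi_{\mu_1}(\xi^{m_1})\cdots\psi_{\mu_n}(\xi^{m_n})x^D=\psi_{-\mu_n}(\xi^{-m_n})\cdots\psi_{-\mu_1}(\xi^{-m_1})x^D .$$

Hence $\mathcal C$ preserves the particle number, and comparing top components gives its action on wave functions.

*The Hamiltonian.* Let $X=\sum_\mu u_\mu^\dagger(1)u_\mu(\zeta)$. This unitary lies in $\mathcal M$ and commutes with $Q$. The first relation (A.3) gives $X=\check R_{-1,0}(\zeta)\,T^{-1}XT$.

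Let $X'=\mathcal CX^\dagger\mathcal C$ be right multiplication by $X$. The conjugation $\mathcal C$ inverts $T$ and maps site $j$ to site $1-j$ with a spin flip. Hence $X'=TX'T^{-1}\check R_{1,2}(\zeta)$. Since $T(\zeta)=X'TX$, iteration gives (3.7).

From (A.1) and (2.1),

$$\check R_{j,j+1}(e^{i\epsilon})=1-i\epsilon\,\frac{\pi a}{\eta}\,(\mathsf h_j+\text{const})+O(\epsilon^2).$$

Let $A$ be as in (3.8), put $U_\epsilon=T^{-1}T(e^{i\epsilon})$, and take $n$ large in (3.7). Then $A$ commutes with $X_n^-$, and both $A$ and $\sum_j[\mathsf h_j,A]$ commute with $X_n^+$. Therefore, in norm,

$$U_\epsilon AU_\epsilon^{-1}=A-i\epsilon\,\frac{\pi a}{\eta}\sum_j[\mathsf h_j,A]+O(\epsilon^2).$$

By (3.3), $U_\epsilon v$ is differentiable at $\epsilon=0$ exactly if $v$ lies in the domain of $H_\eta$, and the derivative is then $-i(\pi a/\eta)H_\eta v$. This proves (3.8). Since the local operators are a core for the generator of the dynamics [23], $e^{itH_\eta}$ implements it.
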